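# The Gaiotto–Moore–Neitzke conjecture for SL(2) Hitchin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaiotto, Moore and Neitzke conjectured that Hitchin's hyperkähler metric is determined by an integral equation built from the periods and finite trajectories of quadratic differentials. We prove this for $SL_2$ Higgs bundles on every closed surface of genus at least two, wherever the shortest saddle connection is longer than an absolute constant. We also prove the integral equation in the presence of poles of any order at least two. As a consequence we obtain the sharp rate of convergence of the Hitchin metric to the semiflat metric, with its leading coefficient.

## 1. Results

### Setting

Let $q$ be a holomorphic or meromorphic quadratic differential on a compact Riemann surface, with simple zeros and no simple poles. On the complement $S$ of the poles, $|q|$ is a complete flat metric with cone angle $3\pi$ at the zeros. A *saddle connection* is a straight segment between two zeros, possibly equal, with no zero in its interior. We assume that one exists and write $\ell$ for the minimal length. Replacing $q$ by $R^2q$ multiplies $\ell$ by $R$.

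Let $\Sigma\to S$ be the double cover on which $\lambda=\sqrt q$ is defined. Let $\iota$ be its involution and $\Sigma^\circ$ the complement of the branch points. Let $\Gamma$ be $H_1(\Sigma^\circ;\mathbb Z)$ modulo sums of two small loops around branch points, possibly the same one. Write $\langle\,,\rangle$ for the intersection form and $Z_\gamma=\int_\gamma\lambda$.

An oriented segment in $\Sigma$ has *direction* $\vartheta$ if $\lambda$ has phase $\vartheta$ along it. A segment in $S$ thus has two opposite directions. Let $\mathcal E$ be the set of saddle connections $e$ with a choice of direction $\vartheta_e$. These directions are called *active*.

Lift $e$ to a segment $\tilde e$ of direction $\vartheta_e$. Define $\gamma_e\in\Gamma$ by following $\tilde e$, making a clockwise half-turn in $\Sigma$ around its endpoint, returning along $\iota\tilde e$, and closing up with an anticlockwise half-turn. This class is independent of the lift. We abbreviate the subscript $\gamma_e$ to $e$, so $Z_e=2|e|e^{i\vartheta_e}$.

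For a maximal flat cylinder $A$ of finite height, with a direction $\vartheta_A$, let $\gamma_A$ be the sum of the two lifts of its core curve with that direction. We call $q$ *generic* if parallel saddle connections have proportional classes in $H_1(\Sigma;\mathbb R)$.

A *harmonic bundle* consists of a holomorphic $SL_2$-bundle $E$ on $S$, a traceless holomorphic Higgs field with $\varphi^2=q\cdot\mathrm{id}$, and a unit-determinant metric whose Chern connection satisfies $F_D+[\varphi,\varphi^*]=0$. No condition is imposed at the poles. The connections
$$\nabla_\zeta=\zeta^{-1}\varphi+D+\zeta\varphi^*,\qquad\zeta\in\mathbb C^*,$$
are flat.

On $\Sigma^\circ$ write $\varphi=\lambda\sigma$, and let $L,L'$ be the eigenlines of $\sigma$ with eigenvalues $1,-1$. The projection $D^L$ of $D$ to $L$ along $L'$ is flat. Indeed, in a holomorphic eigenframe the connection form has type $(1,0)$, and $[\varphi,\varphi^*]$ has zero diagonal. Let $\Upsilon$ be the holonomy of $D^L$ and put
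$$e^{i\theta_\gamma}=\Upsilon_\gamma/|\Upsilon_\gamma|,\qquad X^{\rm sf}_\gamma(\zeta)=\exp(-Z_\gamma/\zeta+i\theta_\gamma-\zeta\bar Z_\gamma).$$

When $\arg\zeta$ is inactive, the flat sections of $\nabla_\zeta$ that decay along trajectories of that direction define *spectral coordinates* $X(\zeta):\Gamma\to\mathbb C^*$, constructed in §3. If $q$ has poles, these include the Fock–Goncharov coordinates of the WKB triangulation. Finally, set
$$\mathcal K_ef(\zeta)=\frac1{4\pi i}\int_0^{e^{i\vartheta_e}\infty}\frac{\zeta'+\zeta}{\zeta'-\zeta}\,f(\zeta')\frac{d\zeta'}{\zeta'},$$
and define $\mathcal K_A$ likewise.

### Statements

**Theorem A.** *There is an absolute constant $\ell_0$ with the following property. If $\ell\ge\ell_0$, the spectral coordinates of every harmonic bundle are defined on all inactive rays. If $q$ is also generic, they satisfy*
$$X_\gamma=X_\gamma^{\rm sf}\exp\Big(\sum_{e\text{ not closed}}\langle\gamma,\gamma_e\rangle\,\mathcal K_e\log(1+X_e)-2\sum_A\langle\gamma,\gamma_A\rangle\,\mathcal K_A\log(1-X_{\gamma_A})\Big).\tag{1}$$
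*The sums converge absolutely, and iteration of (1) starting from $X^{\rm sf}$ converges geometrically to $X$.*

Up to conventions, (1) is the equation of [GMN1, GMN2]. The weights $1$ and $-2$ are their BPS counts, interpreted as Donaldson–Thomas invariants in [BS, Ha]. Propositions 5 and 8 give a version for nongeneric $q$.

Now let $S$ be closed, and let $\mathcal M'$ be the moduli space of $SL_2$ Higgs bundles for which $q$ has simple zeros. We normalize Hitchin's metric $g$ as in [DN, M2], and write $\omega=g(I\cdot,\cdot)$. By [Hi], the hyperkähler structure is encoded in the forms
$$\varpi_\zeta(v,w)=\int_S\operatorname{tr}(\delta_v\nabla_\zeta\wedge\delta_w\nabla_\zeta),\qquad\varpi_\zeta=\zeta^{-1}\omega_{\mathbb C}-\omega-\zeta\bar\omega_{\mathbb C}.$$
Let $\{\,,\}$ be the cup product on $H^1(\Sigma;\mathbb C)$. For one-forms with values in this space, put $\{\alpha\wedge\beta\}(v,w)=\{\alpha(v),\beta(w)\}-\{\alpha(w),\beta(v)\}$.

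**Theorem B (the GMN metric is the Hitchin metric).** *Let $m_0\in\mathcal M'$ lie over a generic $q$ with $\ell\ge\ell_0$. For $m$ near $m_0$, solve (1) by iteration, using the periods and angles of $m$ and the sums and contours of $q$. Then, on every inactive ray,*
$$\varpi_\zeta=\tfrac12\{d\log X(\zeta)\wedge d\log X(\zeta)\}.$$

Generic differentials are dense, so this determines $g$ throughout $\{\ell>\ell_0\}$.

Let $g_{\rm sf}$ be the usual semiflat metric and $\theta^0$ the usual angle coordinates on the Hitchin fibres, recalled in §7.

**Theorem C.** *Let $q=R^2q_1$, with $q_1$ in a compact set of holomorphic differentials with simple zeros. No genericity is assumed. For large $R$, $(q,\theta)$ is a coordinate system. Uniformly on the fibres, in the norm of $g_{\rm sf}$,*
$$\omega=\omega_{\rm sf}-\frac i\pi\sum_{e\in\mathcal E}\partial\bar\partial\Big(e^{i\theta^0_e}K_0(2|Z_e|)\Big)+O(\ell e^{-8\ell}),\tag{2}$$
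*where $K_0$ is the modified Bessel function. On the Hitchin section,*
$$g(\dot q,\dot q)=\big(1+O(\ell e^{-8\ell})\big)\,2\!\int_S\frac{|\dot q|^2}{|q|}-\frac2\pi\sum_{e\in\mathcal E}K_0(2|Z_e|)\,|\dot Z_e|^2.\tag{3}$$
*In particular $g-g_{\rm sf}=O(\ell^{-1/2}e^{-4\ell})$, and this order is attained over every ray $\{R^2q_1\}$.*

Each saddle connection occurs twice in $\mathcal E$, once for each direction.

### Earlier work

On closed surfaces, Mazzeo–Swoboda–Weiss–Witt [MSWW] proved polynomial decay of $g-g_{\rm sf}$. Exponential decay was proved by Dumas–Neitzke [DN] on the Hitchin section, and by Fredrickson [Fr] and Mochizuki [M1] in general. The best rate I know is Mochizuki's [M2]: $O(e^{-(2-\epsilon)\ell})$ in general, and $O(e^{-(4-\epsilon)\ell})$ for Higgs bundles with a symmetric pairing or after subtracting an auxiliary term. To my knowledge the general sharp rate, the leading coefficient and the exact formula were all open.

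With poles, Fredrickson–Mazzeo–Swoboda–Weiss [FMSW] obtained the sharp rate on the four-punctured sphere, without the coefficient. Tulli [T] treated the Ooguri–Vafa example, and Fredrickson–Zimet [FZ] constructed related model metrics. For double poles, Holdt [Ho] derives an equation of type (1) on a generic locus, up to a constant factor, and constructs a twistor metric. He leaves its equality with the $L^2$ metric open, recording a strategy suggested by Neitzke.

Allegretti [A] proved the leading asymptotics of the shear coordinates of harmonic diffeomorphisms. For generic differentials and large $R$, Theorem A computes his map from stability conditions to Teichmüller space exactly (Corollary 10).

We do not treat higher rank, simple poles, small $\ell$, or the $L^2$ metric in the presence of poles.

### Method

The Riemann–Hilbert strategy is that of [GMN2]. Abelianization by decaying lines on closed surfaces is due to Fenyes [Fe], following Bonahon's shear-bend coordinates [Bo]. Two further observations make the proof possible.

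1. A flat connection lets us push trajectories away from the zeros. So we need no local model there, and the estimates are uniform in $\zeta$.
2. As the direction rotates, the abelianized connection has curvature concentrated at saddle connections. This gives a convergent wall-crossing formula even when the active rays are dense.

## 2. Decaying sections

Throughout, $\ell\ge\ell_0$, and we enlarge $\ell_0$ finitely many times. Put $n_e=|e|/\ell$. The universal cover $\tilde S$ is CAT(0).

**Lemma 1.** *There is an absolute constant $K$ such that, for $t\ge1$:*

*(a) A ball of radius $t\ell$ in $\tilde S$ contains at most $K^t$ zeros.*

*(b) We have $\sum_{n_f\le t}|\langle\gamma_e,\gamma_f\rangle|\le n_eK^t$. With any $\gamma$ in place of $\gamma_e$, the sum is at most $C_\gamma K^t$, where $C_\gamma$ depends only on $\operatorname{length}(\gamma)/\ell$.*

*(c) If a zero of $\tilde S$ is joined to two points of a straight segment by straight segments transverse to it, the three segments bound a Euclidean triangle.*

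*Proof.* Zeros are $\ell$-separated. So each ball of radius $\ell/4$ is a ball in the plane or in the $3\pi$-cone, and is covered by boundedly many balls of radius $\ell/8$. Iterating gives (a).

A saddle connection in $\tilde S$ is determined by its endpoints. Thus at most exponentially many of length $\le t\ell$ meet a given segment of length $\ell$. Each contributes a bounded amount to the intersection numbers, which gives (b).

In (c), an interior zero would force the angle sum to be nonpositive, by Gauss–Bonnet. ∎

We assume $K^{1/\ell}\le e^{1/10}$. The next lemma is a form of Simpson's main estimate [Si].

**Lemma 2.** *At distance $d\ge4$ from the zeros, $|\sigma-\sigma^*|+|D\sigma|\le C/d$, with $C$ absolute.*

*Proof.* Work on an immersed flat disc $|w|<d$, where $\varphi=\sigma\,dw$. For $f=|\sigma|^2-2=\frac12|\sigma-\sigma^*|^2$, Hitchin's equation gives
$$f_{w\bar w}=|D_w\sigma|^2+|[\sigma,\sigma^*]|^2=|D_w\sigma|^2+8f+2f^2.$$
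Comparison with the supersolution $3d^2/(d^2-|w|^2)^2$ gives $f=O(d^{-2})$ on $|w|\le2$. Integration against a cutoff then gives $\|D_w\sigma\|_{L^2(|w|\le1)}=O(1/d)$. The curvature and $D_{\bar w}D_w\sigma=[[\sigma,\sigma^*],\sigma]$ are pointwise $O(1/d)$. Interior estimates for $\bar\partial$ in a radial gauge finish the proof. ∎

Put $r=\ell/10$. Let $S_0$ be the set at distance $\ge r/20$ from the zeros. Call a point *thick* if its distance from the zeros is $\ge2r$. Fix a small absolute $\delta>0$. For $\ell_0$ large, Lemma 2 gives the following condition with $\lambda'=\lambda$:
$$\varphi=\lambda'\sigma\ \text{ on }\Sigma^\circ,\qquad|\lambda'-\lambda|+|\sigma-\sigma^*|+|D\sigma|<\delta/10\ \text{ over }S_0.\tag{H}$$
For use in §6, we allow in §§2–5 any pullback of a harmonic bundle by a diffeomorphism, provided it satisfies (H). The flat geometry always refers to $q$, while $Z$ denotes the periods of $\lambda'$.

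Write $\Lambda=|\zeta|+|\zeta|^{-1}$ and $\Theta_\zeta=[\arg\zeta-\frac12,\arg\zeta+\frac12]$. A flat $SL_2$-connection $\nabla$ on $S$ is *$\zeta$-admissible* if
$$|\nabla-D-(\zeta^{-1}\lambda+\zeta\bar\lambda)\sigma|<\delta\Lambda\quad\text{on }S_0.$$
By (H), $\nabla_\zeta$ is $\zeta$-admissible. Until §5, fix a $\zeta$-admissible $\nabla$ and consider only directions in $\Theta_\zeta$. Let $V\cong\mathbb C^2$ be its space of flat sections on $\tilde S$.

A *ray* is an infinite path of constant direction. At a zero it may turn left or right, meaning that it continues with angle $\pi$ on that side. It may also start at a zero.

A ray crosses the disc of radius $r$ about a zero along a chord of a Euclidean half-disc. If this chord passes within $r/10$ of the zero, replace it by two segments through the point at distance $r/10$ on its perpendicular bisector. Apart from an initial piece, the resulting *detoured ray* lies in $S_0$, and its direction deviates by less than $1/8$. Since $\nabla$ is flat, detours do not change parallel transport.

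The *slope* of a line in $L\oplus L'$ is $u=s_2/s_1$, where $s_1,s_2$ are components in unit frames of $L,L'$.

**Lemma 3.**

*(a) The flat sections bounded along a detoured ray $\rho$ form a line $a(\rho)\in\mathbb P(V)$, holomorphic in $\nabla$. At thick points of $\rho$ its slope satisfies $|u|\le1/4$. The two ends of a bi-infinite ray give distinct lines.*

*(b) Suppose two rays leave a thick point together and separate at a zero at distance $T$. Their slopes at the initial point differ by at most $\frac12e^{-\Lambda T/2}$.*

*(c) If $\rho_j\to\rho$ locally uniformly, then $a(\rho_j)\to a(\rho)$.*

*(d) Consider a path of initial conditions $(x,\vartheta)$, of bounded length and lying over a compact subset of $\tilde S$. If none of its rays meets a zero up to time $T$, all their lines are within $Ce^{-T}$ of each other. The constant is locally uniform in $\nabla$ and $\zeta$.*

*Proof.* Along a detoured ray use unit frames parallel for the orthogonal projections of $D$. For $\delta$ small, flatness reads
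$$\dot s=(\operatorname{diag}(-\kappa,\kappa)+N)s,\qquad\operatorname{Re}\kappa\ge\Lambda\cos\tfrac58>\tfrac45\Lambda,\qquad|N_{ij}|\le\Lambda/100.$$
Hence
$$\dot u=2\kappa u+N_{21}+(N_{22}-N_{11})u-N_{12}u^2.\tag{4}$$
Backward in time, the discs $|u|\le1/4$ and $|u|\le1$ are invariant, and distances in them contract at rate at least $\Lambda$.

So exactly one solution stays in the smaller disc. It is a uniform limit of backward transports of $L$, hence holomorphic in $\nabla$. Its sections decay exponentially. All other sections grow, because wedge products are constant. For the opposite end of a bi-infinite ray, $L$ and $L'$ are exchanged. This proves (a).

In (b), the detoured rays agree for time at least $T-r\ge T/2$.

Every stretch of a ray of length $7r$ contains a point at distance $\ge3r$ from the zeros. Suppose $\rho(t)$ is such a point and $\rho'(t)$ lies within a small fixed multiple of $1/\Lambda$ of it. Then $a(\rho')$ has slope $|u|\le1$ at $\rho(t)$. Backward contraction gives $\operatorname{dist}(a(\rho),a(\rho'))\le Ce^{-2t}$, which proves (c).

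In (d), the points at times $t\le T$ move with speed $O(T)$. Apply the same estimate in $O(T)$ steps. ∎

## 3. Spectral coordinates

Call $(x,\vartheta)\in\Sigma^\circ\times\Theta_\zeta$ *regular* if its trajectory meets no zero. It then has a forward line $a$ and a backward line $b$, with $b(x,\vartheta)=a(\iota x,\vartheta)$.

A segment with regular endpoints is *good* in either of two cases:

- $\vartheta$ is fixed and inactive, and $x$ moves along a straight transversal;
- $x$ is fixed and lies on no saddle connection, and $\vartheta$ varies.

By Lemma 1, a good segment has $O(e^{T/10})$ points whose forward or backward ray meets a zero within time $T$. Between these points, $a$ and $b$ oscillate by $O(e^{-T})$. Thus $a$ and $b$ have bounded variation and are the sums of their jumps. The jumps with hitting time $\ge T$ have total size $O(e^{-T/2})$.

A common jump of $a$ and $b$ would lie on a saddle connection, so there is none. By Lemma 3(a),(c), we can therefore locally choose a basis of $V$ in which
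$$a=[1:\mathsf a],\qquad b=[\mathsf b:1],\qquad|\mathsf a|,|\mathsf b|\le\tfrac12.\tag{5}$$

For pairs $P=(a,b)$ and $P'=(a',b')$, projection $a\to a'$ along $b$ is multiplication by $e^{\psi(P,P')}$ in the frames $(1,\mathsf a)$, where
$$\psi(P,P')=\log(1-\mathsf a\mathsf b)-\log(1-\mathsf a'\mathsf b).$$
Note that $\psi$ vanishes when $a$ is constant and telescopes when $b$ is constant.

Define transport along a good segment by composing these projections over a partition into regular points, and letting the mesh tend to zero. Since there are no common jumps, the limit exists. It equals the absolutely convergent product of $e^{\psi(P_-,P_+)}$ over the jumps of $a$.

For fixed inactive $\vartheta$, the lines $a,b$ are constant along trajectories. Transport in a flow box therefore depends only on the endpoints, and defines a rank one local system on $\Sigma^\circ$. Let $X^\vartheta_\gamma(\nabla)\in\mathbb C^*$ be its holonomy. It is holomorphic in $\nabla$. The projections preserve the wedge pairing of $a$ with $b$, so $X^\vartheta_{\iota\gamma}=(X^\vartheta_\gamma)^{-1}$. We define
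$$X(\zeta)=X^{\arg\zeta}(\nabla_\zeta).$$

**Near a zero.** The three prongs of direction $\vartheta$, in anticlockwise order, give distinct lines. Span them by $s_1,s_2,s_3$ with $s_1+s_2+s_3=0$. On a shrinking polygon around the zero, the total size of all jumps other than the prong crossings tends to zero.

Start between prongs 1 and 2. In the limit, an anticlockwise half-turn in $\Sigma$ acts by $s_1\mapsto-s_3\mapsto s_2$ from one sheet, and by $s_2\mapsto-s_1$ from the other. A full turn has holonomy $-1$, so $X^\vartheta$ is defined on $\Gamma$.

**Cross ratios.** Suppose $0<\vartheta-\vartheta_e<\pi$, and $(a,b)=(\alpha,\beta)$ is constant along the interior of $\tilde e$. Let $\mu$ and $\mu'$ be the third prong lines at its initial and final points. Choose an affine coordinate on $\mathbb P(V)$ with $\beta=\infty$.

By the rule just found, the clockwise half-turn sends $(\alpha,1)$ to $(\alpha-\mu',0)$. The anticlockwise one sends $(\mu-\alpha,0)$ to $(\alpha,1)$. Hence
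$$X^\vartheta_e=\frac{\mu'-\alpha}{\alpha-\mu}.\tag{6}$$
This applies when $e$ crosses a strip of trajectories joining poles. It identifies $X^\vartheta_{-\gamma_e}$ with the Fock–Goncharov cross ratio of that strip.

## 4. Wall-crossing

Orient $e\in\mathcal E$ along $\tilde e$. Extend it in both directions, keeping angle $\pi$ on its left at every zero. Let $a_l,b_l$ be the forward and backward lines of this path. Define $a_r,b_r$ using the right side, and put
$$Q_e=\frac{(a_r-b_l)(a_l-b_r)}{(a_l-b_l)(a_r-b_r)}.$$
This cross ratio does not depend on the orientation of $e$. In the coordinates (5) given by unit frames at a thick point of $e$,
$$Q_e=\frac{(1-\mathsf a_r\mathsf b_l)(1-\mathsf a_l\mathsf b_r)}{(1-\mathsf a_l\mathsf b_l)(1-\mathsf a_r\mathsf b_r)}=1+\frac{(\mathsf a_l-\mathsf a_r)(\mathsf b_l-\mathsf b_r)}{(1-\mathsf a_l\mathsf b_l)(1-\mathsf a_r\mathsf b_r)}.$$
Lemma 3(b), applied in both directions, gives
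$$|\log Q_e|\le e^{-\Lambda|e|/2}.\tag{7}$$

**Proposition 4.** *For inactive $\vartheta_1<\vartheta_2$ in $\Theta_\zeta$,*
$$X^{\vartheta_2}_\gamma=X^{\vartheta_1}_\gamma\prod_{\vartheta_1<\vartheta_e<\vartheta_2}Q_e^{\langle\gamma,\gamma_e\rangle}.$$

*Proof.* Represent $\gamma$ by a polygon in the thick part, with short sides transverse to all directions in $\Theta_\zeta$. Choose its vertices on no saddle connection and regular for $\vartheta_1,\vartheta_2$.

For each side $s$, the rectangle $s\times[\vartheta_1,\vartheta_2]$ has good edges. The ratio $X_\gamma^{\vartheta_2}/X_\gamma^{\vartheta_1}$ is the product of the transports around these rectangles. Since $s$ is short, one basis gives (5) on the whole rectangle. We may assume that $s$ crosses trajectories from right to left.

Choose oriented affine coordinates $(\xi,\eta)$ with $s\subset\{\xi=0\}$, in which the trajectories are the lines $\eta=c+k\xi$, traversed with $\xi$ increasing. Then $(c,k)$ are coordinates on the rectangle.

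Let $W^+$ and $W^-$ be the closed sets where the forward and backward rays, respectively, meet a zero within time $T$. By Lemma 1(c), the contribution of each zero lies on one line $c+k\xi_0=\eta_0$. Here $\xi_0>0$ for $W^+$ and $\xi_0<0$ for $W^-$.

These $O(e^{T/10})$ lines cut the rectangle into convex cells. On each cell $P=(a,b)$ oscillates by $O(e^{-T})$, by Lemma 3(d). Choose one regular value $P$ in each cell.

Across an edge, at least one of $a,b$ changes by only $O(e^{-T})$. So $\psi(P,P')+\psi(P',P)=O(e^{-T})$ for adjacent cells. There are $O(e^{T/5})$ edges. Up to $O(e^{-4T/5})$, the sum of $\psi$ along the boundary therefore equals the total of its sums around the interior vertices. The boundary sum tends to the logarithm of the boundary transport as $T\to\infty$.

At a vertex outside $W^+\cap W^-$, one of $a,b$ is constant up to $O(e^{-T})$ on all adjacent cells. Such vertices contribute $O(e^{-4T/5})$ in total.

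A vertex in $W^+\cap W^-$ is a crossing of $s$ with a lift of a saddle connection $e$. Near it, the lines of $W^+$ lie in the quadrants $\Delta c\,\Delta k<0$, and those of $W^-$ lie in the other two. So in each quadrant one of $a,b$ is constant up to $O(e^{-T})$.

By Lemma 3(c), the limiting pairs on the successive half-axes $\Delta c<0$, $\Delta k>0$, $\Delta c>0$, $\Delta k<0$ are
$$(a_r,b_r),\quad(a_l,b_r),\quad(a_l,b_l),\quad(a_r,b_l).$$
The sum around the vertex thus telescopes to $-\log Q_e$, with error $O(e^{-T})$ per adjacent cell. This crossing contributes $-1$ to $\langle\gamma,\gamma_e\rangle$.

Now let $T\to\infty$. The sum over crossings converges absolutely by (7) and Lemma 1. ∎

For an oriented $e$, let $e_1,e_2,\dots$ be the finite or infinite sequence of saddle connections that follow it when one always turns right. Put
$$F_e=1+X_{e_1}+X_{e_1}X_{e_2}+\cdots,$$
where $X$ denotes the limit of $X^\vartheta$ as $\vartheta\downarrow\vartheta_e$. Define $F'_e$ in the same way from the opposite orientation of $e$, with the same direction $\vartheta_e$.

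**Proposition 5.** *If $\vartheta_e$ is interior to $\Theta_\zeta$, then $Q_e=1+X_eF_eF_e'$.*

*Proof.* As $\vartheta\downarrow\vartheta_e$, rays from the interior of $\tilde e$ avoid zeros for a time tending to infinity. So $(a,b)\to(a_l,b_r)$ along $\tilde e$, with total variation tending to zero. Each prong converges to a ray that always turns left. Thus (6) holds in the limit, with $\alpha=a_l$ and $\beta=b_r=\infty$. The same applies to each $e_j$.

All the $e_j$ have the same line $b_r$. Put $e_0=e$ and $\alpha_j=a_l(e_j)$. If the sequence ends at $e_n$, put $\alpha_{n+1}=a_r$. Otherwise $\alpha_j\to a_r$ by Lemma 3(c). Formula (6) gives
$$X_{e_j}=\frac{\alpha_{j+1}-\alpha_j}{\alpha_j-\alpha_{j-1}}\qquad(j\ge1),$$
and $\alpha_1=\mu'$. Summing, $F_e=(a_r-\alpha)/(\mu'-\alpha)$.

Reversing the orientation in this identity of cross ratios gives $F'_e=(\alpha-\mu)/(\alpha-b_l)$. Therefore
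$$1+X_eF_eF_e'=\frac{a_r-b_l}{\alpha-b_l}=Q_e.\qquad∎$$

The next lemma is close to the analysis of generic directions in [BS].

**Lemma 6.** *Let $q$ be generic. Each component of the union of the saddle connections in one direction is one of the following:*

1. *a single non-closed $e$, with $Q_e=1+X_e$;*
2. *a single loop $e$, with $Q_e=(1-X_e)^{-1}$;*
3. *two non-closed edges $e,f$ forming one boundary circle of a cylinder, with $Q_e=(1+X_e)/(1-X_eX_f)$.*

*Consequently, the exponent in (1) equals $\sum_{e\in\mathcal E}\langle\gamma,\gamma_e\rangle\mathcal K_e\log Q_e$.*

*Proof.* We first exclude two subgraphs $H$: a loop with an attached edge, and three edges joining two vertices.

A linear relation among the classes of the edges of $H$ is the boundary of a compactly supported $\iota$-odd two-chain. So the number of independent relations is at most the number of relatively compact components $U$ of $S\setminus H$ over which $\Sigma$ splits.

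On such a $U$, the form $\lambda$ is single-valued. Its boundary corners have angles $\pi$ or $3\pi$, so $\lambda$ has nonzero integral on each boundary circle. By Stokes' theorem, $U$ has at least two boundary circles.

A neighbourhood of the first graph has two boundary circles. A relation would make $S$ closed with exactly two zeros, whereas the number of zeros on a closed surface is divisible by four. A neighbourhood of the second has at most three boundary circles, so there is at most one relation. In both cases the classes span a space of dimension at least two, contradicting genericity.

Now suppose distinct parallel edges $e,f$ meet. Neither is a loop. Each common endpoint contributes $\pm1$ to $\langle\gamma_e,\gamma_f\rangle$, according to their cyclic order there. The pairing vanishes, so they share both endpoints, with opposite orders. They therefore form a closed path with all angles $\pi$ on one side. No third edge can be attached. This proves the classification.

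For a suitable orientation, $F'_e=1$ in all three cases. The series $F_e$ equals $1$, $(1-X_e)^{-1}$ and $(1+X_f)/(1-X_eX_f)$, respectively. Proposition 5 gives the stated formulas.

Components of types 2 and 3 correspond bijectively to boundary circles of maximal cylinders. Along such a circle the half-turns combine to give $\sum\gamma_e=\gamma_A$. A finite cylinder has two boundary circles. The class of an infinite cylinder surrounds punctures and pairs trivially with $\Gamma$. This proves the last assertion. ∎

## 5. Proof of Theorem A

**Lemma 7.** *Uniformly over inactive directions, $X_\gamma(\zeta)e^{Z_\gamma/\zeta+\zeta\bar Z_\gamma}$ tends to $\Upsilon_\gamma$ as $\zeta\to0$, and to $1/\bar\Upsilon_\gamma$ as $\zeta\to\infty$.*

*Proof.* For $|\zeta|\le1$, the off-diagonal entries in (4) are bounded, because $\varphi$ is diagonal. For small $\zeta$ a disc $|u|\le C|\zeta|$ is therefore backward invariant. So $a$ has slope $O(\zeta)$ at thick points.

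Represent $\gamma$ by a fixed polygon in the thick part, perturbed slightly to make its sides good. Identify $a$ with $L$ by projection along $L'$. The diagonal part of $\nabla_\zeta$ on $L$ is $D^L+\zeta^{-1}\lambda'+O(\zeta)$. The off-diagonal part contributes $O(u)=O(\zeta)$ to the logarithm of the transport.

By Lemma 3(b), a jump with hitting time $T\ge2r$ contributes $O(e^{-\Lambda T/2})$. By Lemma 1, the sum of these contributions tends to zero uniformly. This gives the first limit.

The antilinear quaternionic structure of the $SU(2)$-bundle $E$ intertwines $\nabla_\zeta$ and $\nabla_{-1/\bar\zeta}$. Adding $\pi$ to the direction exchanges the sheets. Hence
$$X_\gamma(-1/\bar\zeta)=1/\overline{X_\gamma(\zeta)},\qquad Q_{-e}(-1/\bar\zeta)=\overline{Q_e(\zeta)},\tag{8}$$
where $-e$ is $e$ with the opposite direction, so that $\gamma_{-e}=-\gamma_e$. The second limit follows. ∎

Parametrize each ray in $\mathbb C^*$ by $s=\log|\zeta|$. Put
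$$\|f\|=\|f\|_{L^1}+\|f\|_{H^1},\qquad\|f\|_*=\|f\|_\infty+\|f'\|_{L^2}.$$
On every ray other than the contour,
$$\|\mathcal K_ef\|_*\le C\|f\|,\tag{9}$$
with $C$ independent of the angle. To see this, write the kernel as $\coth(w/2)$, where $w=\log(\zeta'/\zeta)$ and $|\operatorname{Im}w|\le\pi$. The part $2/w$ is a uniformly bounded Fourier multiplier. The remainder is bounded, and its derivative has uniformly bounded $L^1$ norm on horizontal lines.

**Proposition 8.** *Whether or not $q$ is generic, $X_\gamma=X^{\rm sf}_\gamma e^{y_\gamma}$, where*
$$y_\gamma=\sum_{e\in\mathcal E}\langle\gamma,\gamma_e\rangle\,\mathcal K_e\log Q_e.\tag{10}$$

*Proof.* The function $Q_e(\zeta)$ is holomorphic for $|\arg\zeta-\vartheta_e|<1/2$. By (7) and Cauchy's estimate,
$$\|\log Q_e\|\le Ce^{-|e|/2}\tag{11}$$
on every ray within angle $1/4$ of $\vartheta_e$. Thus (10) converges uniformly and is bounded.

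Rotating the contour continues $\mathcal K_e\log Q_e$ across its ray from either side, with the same bound. The continuation from the side of larger argument exceeds the other by $\log Q_e$.

Fix an inactive $\vartheta$. Continue each term of (10) from that ray to the sector $|\arg\zeta-\vartheta|<1/8$, and call the sum $y^\vartheta$. By Proposition 4, $Xe^{-y}=X^\vartheta e^{-y^\vartheta}$ on the inactive rays of this sector. The right side is holomorphic.

So $X_\gamma e^{-y_\gamma+Z_\gamma/\zeta+\zeta\bar Z_\gamma}$ extends holomorphically to $\mathbb C^*$. By Lemma 7 it is bounded, hence equal to a constant $c$.

Along an inactive ray, $y_\gamma$ has limits $y_{0,\gamma}$ at $0$ and $-y_{0,\gamma}$ at $\infty$. Pairing $e$ with $-e$ and using (8) shows that $y_{0,\gamma}$ is real. Lemma 7 now gives
$$ce^{y_{0,\gamma}}=\Upsilon_\gamma,\qquad ce^{-y_{0,\gamma}}=1/\bar\Upsilon_\gamma.$$
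Therefore $c=e^{i\theta_\gamma}$ and $y_{0,\gamma}=\log|\Upsilon_\gamma|$. ∎

Together with Lemma 6, this proves (1). It remains to study the iteration, which we do with complex parameters.

Fix a generic $q$, and let $Z^q$ denote the periods of $\lambda$. In $X^{\rm sf}$ allow independent complex parameters $Z,\tilde Z,\theta$, with $\tilde Z$ replacing $\bar Z$, subject to
$$|Z_e-Z_e^q|\le n_e,\qquad|\tilde Z_e-\bar Z^q_e|\le n_e,\qquad|\operatorname{Im}\theta_e|\le n_e.\tag{12}$$
Consider families $y=(y_e)$, where $y_e$ is a function on the ray of $e$, with norm $\sup_e\|y_e\|_*/n_e$. Set $X_e=X_e^{\rm sf}e^{y_e}$ and define $Q_e$ by the formulas of Lemma 6. Let $\mathcal Ty$ be the right side of (10) for the classes $\gamma_e$. Terms whose contour is the ray of $e$ have coefficient zero.

**Proposition 9.** *Put $\varepsilon=\ell e^{-4\ell}$. On the ball of radius $1/2$, both the norm of $\mathcal Ty$ and the Lipschitz constant of $\mathcal T$ are at most $C\varepsilon$, with $C$ absolute. Its fixed point is holomorphic in the parameters. For a bundle satisfying (H) and (12), this fixed point gives the spectral coordinates.*

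*Proof.* On the unit ball, along the ray of $e$,
$$|X_e|\le e^{-2(\ell-1)n_e\Lambda},\qquad\Lambda=2\cosh s.\tag{13}$$
Also $X_e'=X_e\,(O(\ell n_e\Lambda)+y_e')$. Each formula for $\log Q_e$ is divisible by $X_e$, so
$$\|\log Q_e\|\le C\ell n_ee^{-4(\ell-1)n_e}.$$
By (9) and Lemma 1(b), $\mathcal T$ maps the unit ball holomorphically into the ball of radius $C\varepsilon$. Cauchy's estimate gives the Lipschitz bound. For $\ell_0$ large the iterates converge uniformly, so their limit is holomorphic in the parameters.

The spectral coordinates give a fixed point by Proposition 8. It lies in the ball of radius $1/2$ by (9), (11) and Lemma 1(b). ∎

This proves Theorem A.

Define $\gamma^\vee\in H^1(\Sigma)$ by $\gamma^\vee(\gamma')=\langle\gamma',\gamma\rangle$. Expand the kernel and apply (9) to $\zeta'^{-2}\log Q_e$. This gives $y=y_0+\zeta y_1+O(\zeta^2)$, where
$$y_0=\frac1{4\pi i}\sum_e\gamma_e^\vee\int\log Q_e\,\frac{d\zeta'}{\zeta'},\qquad y_1=\frac1{2\pi i}\sum_e\gamma_e^\vee\int\log Q_e\,\frac{d\zeta'}{\zeta'^2}.\tag{14}$$
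The expansion is uniform in the direction and in the parameters. By Cauchy's estimate it may be differentiated in the parameters.

## 6. Proof of Theorem B

Let $S$ be closed. Then $\{\gamma^\vee,\xi\}=\xi(\gamma)$ for $\xi\in H^1(\Sigma)$.

The derivatives $\dot Z=[\dot q/2\lambda]$ fill the $\iota$-odd part of $H^{1,0}(\Sigma)$. No nonzero odd real homology class annihilates this space. So for nonproportional odd classes, $Z_\gamma/Z_{\gamma'}$ is not a real constant on any open set. It follows that generic differentials are dense.

We use two standard facts about the hyperkähler structure [Hi]. The map $m\mapsto[\nabla_\zeta]$ pulls back the complex structure of the moduli space of flat connections to a complex structure $J_\zeta$, for which $\varpi_\zeta$ has type $(2,0)$. Moreover $J_{-1/\bar\zeta}=-J_\zeta$.

**Step 1: a fixed flat surface.** For $m$ near $m_0$, choose a smooth family of diffeomorphisms $f_m$, with $f_{m_0}=\mathrm{id}$ and $f_m^*q_m=q$ near the zeros. This is possible by the normal form $z\,dz^2$. They lift to the spectral curves and give closed forms $\lambda_m$ on $\Sigma$, equal to $\lambda$ near the branch points.

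Pull back the harmonic bundles by $f_m$, and identify them so that $\sigma$ is independent of $m$. To do this, use a cyclic vector for $\varphi$ near each zero and the eigenlines elsewhere. The intertwining condition is linear, so these local identifications, all close to the identity, patch by a partition of unity. Then normalize the determinant.

Conditions (H) and (12) hold near $m_0$. By Proposition 9, the solution in Theorem B is the spectral coordinate of the pulled-back connection, taken along the trajectories of the fixed differential $q$. Pullback by $f_m$ does not change the point $[\nabla_\zeta]$.

**Step 2: a holomorphic family of two-forms.** Put $x^\vartheta=\log X^\vartheta(\nabla_\zeta)$ and
$$\varpi'_\zeta=\tfrac12\{dx^\vartheta\wedge dx^\vartheta\}.$$
On a closed surface, admissibility is open and the lines of bounded sections are gauge invariant. So $X^\vartheta$ is locally a holomorphic function on the moduli space of flat connections. Thus $\varpi'_\zeta$ has type $(2,0)$ for $J_\zeta$.

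We claim that $\varpi'_\zeta$ is independent of $\vartheta$. By Proposition 4, (7) and Cauchy's estimate, the function $\vartheta\mapsto dx^\vartheta$ is the absolutely convergent sum of its jumps. The same then holds for $\varpi'_\zeta$, so it suffices to check one jump.

In an active direction all classes are proportional to one class $\gamma$. By Lemma 6, the jump of $dx$ is $h\,\gamma^\vee\,dx_\gamma$ for some function $h$. The corresponding jump of $\varpi'_\zeta$ is $h\,dx_\gamma\wedge dx_\gamma=0$. This proves the claim.

It follows that $\varpi'_\zeta$ is holomorphic in $\zeta\in\mathbb C^*$.

**Step 3: the poles.** Put $x_0=\log\Upsilon=i\theta+y_0$. By (14),
$$x=-Z/\zeta+x_0+\zeta(y_1-\bar Z)+O(\zeta^2).$$
Since $dZ$ takes values in $H^{1,0}$, we have $\{dZ\wedge dZ\}=0$. Hence
$$\varpi'_\zeta=-\zeta^{-1}\{dZ\wedge dx_0\}+\tfrac12\{dx_0\wedge dx_0\}+\{dZ\wedge d(\bar Z-y_1)\}+O(\zeta).\tag{15}$$

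Now compute the pole of $\varpi_\zeta$ in the gauge of Step 1. There $\delta\varphi=\delta\lambda_m\,\sigma$ vanishes near the zeros. The form $\delta D^L$ is closed, with periods $-\delta x_0$. Therefore
$$\omega_{\mathbb C}(v,w)=\int_\Sigma\big(\delta_v\lambda_m\wedge\delta_wD^L+\delta_vD^L\wedge\delta_w\lambda_m\big)=-\{dZ\wedge dx_0\}(v,w).$$
So $\varpi'_\zeta-\varpi_\zeta$ is bounded at $0$. By (8), both forms are conjugated under $\zeta\mapsto-1/\bar\zeta$, so the difference is also bounded at $\infty$.

The difference is thus independent of $\zeta$. It has type $(2,0)$ for both $J_\zeta$ and $-J_\zeta$, so it vanishes. ∎

## 7. Proof of Theorem C

### The semiflat metric

Near a zero choose a holomorphic frame with $\varphi=\begin{pmatrix}0&1\\z&0\end{pmatrix}dz$, and put $t=\sqrt z$. The section $(1,t)$ extends $L$ across the branch point. In this frame $D^L$ has connection form $dt/2t$ plus a smooth form.

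There is a unique holomorphic one-form $\nu$ on $\Sigma$ such that $D^L+\nu$ has unitary holonomy, say $e^{i\theta^0}$. This connection is that of the limiting configuration, and $\theta^0$ is the usual angle coordinate on the Hitchin fibre. Up to sign, $\nu$ is the auxiliary form of [M2]. Taking periods gives
$$x_0=i\theta^0+\nu,\qquad\nu=2y_0^{1,0},\qquad\theta=\theta^0+\operatorname{Im}\nu.\tag{16}$$

In these coordinates the semiflat Kähler form [MSWW, M2] is
$$\omega_{\rm sf}=-\{dZ\wedge d\bar Z\}+\tfrac12\{d\theta^0\wedge d\theta^0\}.$$
The sections $\theta^0=\mathrm{const}$ are holomorphic, and the fibres have the complex structure of the odd part of $H^{0,1}(\Sigma)$. Thus $\partial\theta^0$ is the $H^{0,1}$-component of $d\theta^0$.

Comparing constant terms in Theorem B, using (15) and (16), gives the exact identity
$$\omega-\omega_{\rm sf}=d\big(\{y_1,dZ\}-2i\{y_0,\partial\theta^0\}\big)-\tfrac12\{d\nu\wedge d\nu\}.\tag{17}$$

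### The leading term

Assume first that $q$ is generic. Because $q_1$ ranges over a compact set, the following hold uniformly:

- the class $\gamma_e$ has norm $O(n_e)$, so (12) allows parameter changes of a fixed size;
- $g_{\rm sf}$ is comparable to $|dZ|^2+|d\theta^0|^2$;
- the Hodge projections and their derivatives in $Z$ are bounded.

By (13), (14) and Cauchy's estimate, $y_0$, $y_1$ and $\nu$ are $O(e^{-4\ell})$ in $C^1$ as functions of $(Z,\theta)$. By (16), $\theta-\theta^0$ is then $O(e^{-4\ell})$ in $C^1$. This last bound extends to nongeneric $q$ by continuity, and shows that $(q,\theta)$ is a coordinate system.

Lemma 6 and Proposition 9 give
$$|\log Q_e-X_e^{\rm sf}|\le C\varepsilon\,n_e\,e^{-2(\ell-1)n_e\Lambda}.$$
Insert this in (14), and use $\int_{\mathbb R}e^{-ks-2|Z|\cosh s}ds=2K_k(2|Z|)$. Up to errors $O(\ell e^{-8\ell})$ in $C^1$,
$$y_0=\frac1{2\pi i}\sum_e\gamma_e^\vee e^{i\theta_e^0}K_0(2|Z_e|),\qquad y_1=\frac1{\pi i}\sum_e\gamma_e^\vee e^{i\theta^0_e}\frac{|Z_e|}{Z_e}K_1(2|Z_e|).$$
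Replacing $\theta$ by $\theta^0$ here costs only an error of the stated size.

Since $K_0'=-K_1$, the one-form in (17) is, to the same accuracy,
$$\frac i\pi\sum_e\partial\Big(e^{i\theta_e^0}K_0(2|Z_e|)\Big).$$
Applying $d$ proves (2) for generic $q$.

For general $q$, approximate by generic differentials. Saddle connections of $q$ persist under small perturbations. Any new one of bounded length is close to a concatenation of at least two old ones, so it has length at least $2\ell-1$. By Lemma 1, all terms of such length are absorbed in the error. This proves (2) in general.

### The Hitchin section

Here $E=K_S^{-1/2}\oplus K_S^{1/2}$ and $\varphi=\begin{pmatrix}0&1\\q&0\end{pmatrix}$, and the harmonic metric is diagonal. The parallel endomorphism $\operatorname{diag}(1,-1)$ exchanges $L$ and $L'$. So $\Upsilon_\gamma=\Upsilon_{\iota\gamma}=\Upsilon_\gamma^{-1}$, and $\nu=0$.

At every zero this endomorphism sends $(1,t)$ to $(1,-t)$. Hence the transports along $\tilde e$ and back along $\iota\tilde e$ cancel in these frames. The two shrinking half-turns contribute $i$ and $-i$. Thus $\theta_e=\theta^0_e=0$.

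Since $\partial\bar\partial K_0(2|Z|)=K_0(2|Z|)\,dZ\wedge d\bar Z$, formula (3) follows from (2).

Finally take $\dot q=q$, so that $|\dot Z_e|=|e|$. All correction terms in (3) have the same sign, and $K_0(x)\sim\sqrt{\pi/2x}\,e^{-x}$. So the relative correction has exact order $\ell^{-1/2}e^{-4\ell}$. ∎

**Corollary 10.** *Let $\phi$ be a generic, complete, saddle-free GMN differential as in [A]. For large $R$, consider the harmonic diffeomorphism with Hopf differential $R^2\phi$. The cross ratios of its target along the WKB triangulation are the values at $\zeta=1$, on the standard saddle classes, of the iterative solution of (1) with $q=R^2\phi/4$ and all $\theta_e=0$.*

*Proof.* The harmonic diffeomorphism corresponds to a diagonal harmonic metric on the Higgs bundle above, with Hopf differential $4q$. The calculation $\theta_e=0$ applies unchanged. The logarithm of the norm of a flat section of $\nabla_1$ is, up to scale, a Busemann function along the harmonic map. So the decaying line of a horizontal ray is the ideal endpoint of its image. Now apply (6) and Theorem A. ∎
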